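\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\xc}{xc}
\newcommand{\eps}{\varepsilon}

\title{Stable set polytopes of perfect graphs have\\ extension complexity $n^{O((\log\log n)^2)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yannakakis proved in 1988 that the stable set polytope of an $n$-vertex perfect graph has a linear extended formulation of size $n^{O(\log n)}$. We improve this to $n^{O((\log\log n)^2)}$. The same bound holds for clique--stable set separators. Both follow from a decomposition of perfect graphs which also solves the Clique versus Independent Set problem on them with $O(\log n\,(\log\log n)^2)$ bits of deterministic communication. This is optimal up to the factor $(\log\log n)^2$, whereas general graphs can require $\Omega(\log^2 n)$ bits. The main structural ingredient is a container lemma for cliques in graphs with no odd hole.
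\end{abstract}

\section{Introduction}

A graph is \emph{perfect} if $\chi(H)=\omega(H)$ for each of its induced subgraphs $H$. Gr\"otschel, Lov\'asz and Schrijver \cite{GLS} showed that colouring and maximum weight stable set can be solved in polynomial time on perfect graphs, using semidefinite programming. It has long been asked whether semidefinite programming is needed.

One form of this question asks for a combinatorial colouring algorithm. Such algorithms were found for square-free Berge graphs by Chudnovsky, Lo, Maffray, Trotignon and Vu\v{s}kovi\'c \cite{CLMTV}, and for perfect graphs of bounded clique number in \cite{CLSS}. Recently Ahmadi, Kothari and Tang \cite{AKT} gave an algorithm for all perfect graphs based on counting walks. It can be viewed as a multiplicative weights method for the semidefinite program.

The other form, due to Yannakakis \cite{Y}, does not depend on the meaning of ``combinatorial''. It asks how large a \emph{linear} program for perfect graphs must be. Let $\STAB(G)$ be the convex hull of the incidence vectors of the stable sets of $G$. Its \emph{extension complexity} $\xc(\STAB(G))$ is the least number of inequalities in a system of linear equations and inequalities whose solution set projects onto $\STAB(G)$. Square-free graphs have only $O(n^2)$ maximal cliques \cite{Farber}, so the graphs of \cite{CLMTV} have polynomial extension complexity. A general perfect graph can have exponentially many maximal cliques and maximal stable sets.

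Two related quantities also come from \cite{Y}. In the \emph{Clique versus Independent Set} problem on $G$, Alice holds a clique $K$, Bob holds a stable set $S$, and they must decide whether $K\cap S=\emptyset$. A \emph{clique--stable set separator} is a family of vertex sets such that, for every clique $K$ and every stable set $S$ disjoint from $K$, some member contains $K$ and is disjoint from $S$.

\paragraph{Previous results.}
Yannakakis \cite{Y} gave a deterministic protocol with $O(\log^2 n)$ bits for every $n$-vertex graph. It yields separators of size $n^{O(\log n)}$, and $\xc(\STAB(G))\le n^{O(\log n)}$ for perfect $G$. Aprile and Faenza \cite{AF} showed how to construct such a formulation efficiently. To our knowledge, these three bounds have remained the best known for perfect graphs, up to the implied constants; see \cite{AF,HL}. The best known lower bound on the extension complexity is $\Omega(n\log n)$ \cite{AFFHM}.

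Polynomial bounds are known for subclasses. Examples are the extension complexity for comparability graphs \cite{Y} and for perfect graphs with a decomposition tree of logarithmic depth \cite{HL}, and separators for perfect graphs with no balanced skew partition \cite{LT}. A hereditary class also has polynomial separators if its graphs contain two linear-size sets that are complete or anticomplete to each other \cite{BLT,LT}. However, Fox \cite{Fox} showed that perfect graphs lack this property.

For general graphs Yannakakis's protocol cannot be improved. Following \cite{Goos,BBGJK}, Pabbaraju \cite{Pab} constructed graphs whose separators have size $n^{\Omega(\log n)}$, and which therefore require $\Omega(\log^2 n)$ bits.

\paragraph{New results.}
Logarithms are to base $2$, and all implied constants are absolute.

\begin{theorem}\label{thm:main}
Let $G$ be a perfect graph with $n\ge4$ vertices. Then:
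\begin{enumerate}
\item[(a)] $\xc(\STAB(G))\le n^{O((\log\log n)^2)}$;
\item[(b)] $G$ has a clique--stable set separator of size $n^{O((\log\log n)^2)}$;
\item[(c)] Clique versus Independent Set on $G$ has a deterministic protocol with $O(\log n\,(\log\log n)^2)$ bits.
\end{enumerate}
The formulation, the separator and the protocol can be constructed by a zero-error randomized algorithm in expected time $n^{O((\log\log n)^2)}$.
\end{theorem}

On every graph at least $\log n$ bits are needed, since for singletons the problem is equality testing. So (c) is optimal up to the factor $(\log\log n)^2$. We do not decide whether the bounds in (a) and (b) can be made polynomial.

All three parts come from one decomposition. Let $W\subseteq V(G)$. A \emph{clique split} of $W$ is a family of subsets of $W$ such that every clique of $G[W]$, including the empty one, lies in some member. A \emph{stable split} is defined in the same way with stable sets. A split with $k$ members has \emph{cost} $\lceil\log k\rceil$. Intersecting the members of a split of $W$ with a set $U\subseteq W$ gives a split of $U$ of the same kind.

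A \emph{splitting tree} is a finite rooted tree whose nodes are labelled by vertex sets, such that the children of each internal node form a clique split or a stable split of that node. Its \emph{cost} is the largest total cost of the splits on a path from the root to a leaf. A tree of cost $b$ has at most $2^b$ leaves.

\begin{theorem}\label{thm:tree}
Every perfect graph $G$ with $n\ge4$ vertices has a splitting tree with root $V(G)$ and cost $O(\log n\,(\log\log n)^2)$ in which every leaf has at most one vertex.
\end{theorem}

\paragraph{Idea of the proof.}
Yannakakis's protocol spends $\log n$ bits to name a vertex, and in return halves the graph. We show that, with no odd hole, the cost of locating a clique is governed by the size of a dominating set rather than by $n$ (Lemma~\ref{lem:container}). Consequently, in a set of edge density $2^{-t}$, Alice can spend $O(t)$ bits so that what remains consists of a set of relative size $2^{-\Omega(t)}$ and a set of density $2^{-2t}$ (Lemma~\ref{lem:sparsify}). Bob can do the same in the complement. Repeating this turns sparse sets into stable sets and dense sets into cliques, and these are easy to handle.

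The difficulty is that too many sparse and dense sets accumulate. Here we use perfection: $2q$ sparse sets can be replaced by $q$ sparse sets that cover almost every vertex half as often, rounded down (Lemma~\ref{lem:merge}). Only the rounding is lost. With $q=\Theta(\log\log n)$ we can afford this loss at each of the $O(\log\log n)$ doublings of $t$.

\paragraph{Preliminaries.}
A perfect graph has no \emph{odd hole}, that is, no induced cycle of odd length at least five. The existence proofs use only the following classical facts. In particular, they do not use the strong perfect graph theorem.
\begin{itemize}
\item (Lov\'asz \cite{Lov}.) The complement of a perfect graph is perfect. Substituting cliques or stable sets for vertices preserves perfection.
\item (Chv\'atal \cite{Chv}.) If $G$ is perfect, then $\STAB(G)$ consists of the vectors $x\ge0$ with $\sum_{v\in K}x_v\le1$ for every clique $K$.
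\end{itemize}

We write $N(v)$ for the set of neighbours of $v$, so $v\notin N(v)$. A \emph{weight function} $w$ assigns a positive real to each vertex, and $w(Y)=\sum_{v\in Y}w(v)$. Put
\[
e_w(Y)=\sum_{v\in Y}w(v)\,w(N(v)\cap Y),
\]
and let $\bar e_w(Y)$ be the same quantity in the complement graph.

\section{From splitting trees to linear programs}\label{sec:deduce}

We first deduce parts (a)--(c) of Theorem~\ref{thm:main} from Theorem~\ref{thm:tree}. This is a version of the standard passage from protocols to formulations \cite{Y,AF}. Fix a tree as in Theorem~\ref{thm:tree}, of cost $b$.

\paragraph{The protocol.}
The players walk down from the root. At a clique split of $W$, Alice names a child containing $K\cap W$. At a stable split of $W$, Bob names a child containing $S\cap W$. The set $K\cap S$ is always contained in the current node, and at a leaf two more bits decide whether it is empty. This takes at most $b+2$ bits.

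\paragraph{The separator.}
For a leaf $W$, let $B_W$ be the set of vertices discarded at stable splits on the path to that leaf. Take the sets $B_W$ and $B_W\cup W$ for all leaves. There are at most $2^{b+1}$ of them.

Suppose $K\cap S=\emptyset$ and the protocol ends at $W$. No vertex of $K$ was discarded at a clique split, and no vertex of $S$ was discarded at a stable split. So $B_W\cup(K\cap W)$ contains $K$ and is disjoint from $S$. It is one of our sets because $|W|\le1$.

\paragraph{The formulation.}
For a node $W$, define the cone
\[
\Gamma(W)=\{(x,\lambda)\in\mathbb R^W\times\mathbb R:\ \lambda\ge0,\ x\in\lambda\cdot\STAB(G[W])\}.
\]
Let $W_1,\dots,W_k$ be the children of $W$.

If they form a stable split, then $\Gamma(W)=\Gamma(W_1)+\dots+\Gamma(W_k)$, with vectors extended by zeros. Indeed, both sides are generated by the vectors $(\mathbf 1_S,1)$ for stable sets $S\subseteq W$.

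If they form a clique split, then $(x,\lambda)\in\Gamma(W)$ if and only if $(x|_{W_i},\lambda)\in\Gamma(W_i)$ for all $i$. This follows from Chv\'atal's theorem, since every vertex and every clique of $G[W]$ lies in some $W_i$.

Introduce variables $(x,\lambda)$ for each node. The relations above are linear equations between the variables of a node and those of its children. At a leaf $\{v\}$ impose $0\le x_v\le\lambda$, at an empty leaf impose $\lambda\ge0$, and at the root impose $\lambda=1$. By induction on the tree, the projection onto the root's variables $x$ is $\STAB(G)$. The system has at most $2^{b+1}$ inequalities.

\section{Containers for cliques in graphs with no odd hole}

The proof of the next lemma uses distance levels and the parity of induced paths, as is common for graphs with no odd hole; see for instance \cite{SS}.

\begin{lemma}\label{lem:container}
Let $H$ be a graph with no odd hole, and let $w$ be a weight function with $w(N(v))\le\Delta$ for all $v\in V(H)$. Let $M\ge1$ be an integer. Let $D,X\subseteq V(H)$ be such that $|D|\le M$ and every vertex of $X$ has a neighbour in $D$. Then there is a family of at most $(3M)^8$ subsets of $X$, each of weight at most $16\Delta$, such that every clique of $H[X]$ lies in one of them.
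\end{lemma}

\begin{proof}
We may assume $X\ne\emptyset$. Note that $w(X)\le M\Delta$. In each component of $H$ fix a root and a breadth-first search tree. A \emph{level} is the set of vertices of one component at a given distance from its root.

The neighbours of a vertex lie in at most three levels, so $X$ meets at most $3M$ levels. A clique meets at most two levels. It therefore suffices to find, for each level $L$ meeting $X$, at most $12M^3$ sets of weight at most $8\Delta$ such that every clique in $X\cap L$ lies in one of them. We then take unions of two such sets and intersect them with $X$. There are at most $(36M^4)^2\le(3M)^8$ of these unions.

If $L$ consists of a root, then this root is in $X$ and so has a neighbour. Hence $w(L)\le\Delta$, and the single set $L$ suffices. So let $L_0,L_1,\dots$ be the levels of one component, and let $L=L_i$ with $i\ge1$.

\medskip\noindent\emph{Paths to the root.}
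For a vertex $c$ of this component, let $P_c$ be the tree path from the root to $c$. Let $C$ be the set of vertices in $L_{i-1}\cup L_i\cup L_{i+1}$ that lie on $P_d$ for some $d\in D$. Then $|C|\le3M$. Order $C$ linearly so that vertices closer to the root come first.

For $c\in C$, let $A_c$ be the set of vertices of $L$ with a neighbour in $P_c$. At most three vertices of $P_c$ have neighbours in $L$, so $w(A_c)\le3\Delta$. A vertex of $L$ on $P_c$ is adjacent to its parent, so $P_c\cap L\subseteq A_c$.

Each $v\in X\cap L$ has a neighbour in $C$; let $c(v)$ be the first one. For $c\in C$, any neighbour of $v$ on $P_c$ belongs to $C$ and is at most $c$ in the order. This gives two facts.
\begin{enumerate}
\item[(1)] If $c<c(v)$, then $v\notin A_c$.
\item[(2)] The only neighbour of $v$ on $P_{c(v)}$ is $c(v)$. Also $v\notin P_{c(v)}$, since otherwise the parent of $v$ would be another such neighbour.
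\end{enumerate}

\medskip\noindent\emph{Parity.}
For each pair of distinct $c,c'\in C$, fix an induced path $Q(c,c')$ between them with all its vertices in $P_c\cup P_{c'}$. Call the pair $\{c,c'\}$ \emph{odd} if this path has odd length.

Call $u,v\in X\cap L$ \emph{separate} if $u\notin A_{c(v)}$ and $v\notin A_{c(u)}$. In that case $c(u)\neq c(v)$, and we write $Q=Q(c(u),c(v))$. By (2), neither $u$ nor $v$ lies on $Q$, the only neighbour of $u$ on $Q$ is $c(u)$, and the only neighbour of $v$ on $Q$ is $c(v)$. Two more facts follow.
\begin{enumerate}
\item[(3)] If $u,v$ are separate and adjacent, then $\{c(u),c(v)\}$ is odd. Otherwise $Q$, $u$ and $v$ form an odd hole.
\item[(4)] Suppose $u,v$ are separate, $\{c(u),c(v)\}$ is odd, and $u,v$ have a common neighbour $z\in L\setminus(A_{c(u)}\cup A_{c(v)})$. Then $u,v$ are adjacent. Otherwise $Q$, $u$, $z$ and $v$ form an odd hole.
\end{enumerate}

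\medskip\noindent\emph{The containers.}
Fix an odd pair $c_1>c_2$, and define three disjoint sets:
\begin{align*}
U_1&=\{v\in X\cap L: c(v)=c_1\},\\
U_2&=\{v\in (X\cap L)\setminus A_{c_1}: c(v)=c_2\},\\
U_0&=\{v\in (X\cap L)\setminus(A_{c_1}\cup A_{c_2}): c(v)<c_2,\\
&\hspace{4.2cm}\text{and both $\{c(v),c_1\}$ and $\{c(v),c_2\}$ are odd}\}.
\end{align*}
By (1) and these definitions, any $u,v$ in two different sets are separate, and $\{c(u),c(v)\}$ is odd. So (4) implies:
\begin{enumerate}
\item[(5)] If $u,z,v$ lie in three different sets $U_j$ and $z$ is adjacent to $u$ and $v$, then $u$ is adjacent to $v$.
\end{enumerate}
In particular, $N(a)\cap U_0=N(b)\cap U_0$ for every edge $ab$ with $a\in U_1$ and $b\in U_2$. Call this set the \emph{block} of $ab$. It has weight at most $\Delta$.

Any two blocks are equal or disjoint. Indeed, suppose that $z$ lies in the blocks of $ab$ and $a'b'$. Applying (5) to $a,z,b'$ shows that $ab'$ is an edge, and hence $N(a)\cap U_0=N(b')\cap U_0$.

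Collect the distinct blocks greedily into groups, closing a group as soon as its weight exceeds $\Delta$. Since the blocks are disjoint and $w(X)\le M\Delta$, there are at most $M+1$ groups. Each has weight at most $2\Delta$.

The containers for $L$ are the sets $A_c$ for $c\in C$, together with the sets $A_{c_1}\cup A_{c_2}\cup B$, where $c_1>c_2$ is an odd pair and $B$ is the union of one of its groups. Each has weight at most $8\Delta$. Their number is at most $3M+\binom{3M}{2}(M+1)\le12M^3$.

\medskip\noindent\emph{Every clique is covered.}
Let $K\subseteq X\cap L$ be a nonempty clique. Choose $a\in K$ with $c_1=c(a)$ maximum. If $K\subseteq A_{c_1}$, we are done. Otherwise choose $b\in K\setminus A_{c_1}$ with $c_2=c(b)$ maximum. Then $c_2<c_1$. By (1) the vertices $a,b$ are separate, and by (3) the pair $\{c_1,c_2\}$ is odd. Moreover $a\in U_1$ and $b\in U_2$.

Let $v\in K\setminus(A_{c_1}\cup A_{c_2})$. The choice of $b$ gives $c(v)<c_2$. So $v$ is separate from both $a$ and $b$ by (1), and $v\in U_0$ by (3). Thus $v$ lies in the block of $ab$, and $K$ lies in one of the containers.
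\end{proof}

We use Lemma~\ref{lem:container} to make a sparse set sparser, at a cost independent of the number of vertices.

\begin{lemma}\label{lem:sparsify}
Let $G$ have no odd hole, and let $Y\subseteq W\subseteq V(G)$. Let $w$ be a weight function with $w(Y)\le1$ and $e_w(Y)\le\sigma^2$. Let $g\ge2$ be an integer with $2^{-g}\le\sigma$. Then there are a set $Y'\subseteq Y$ with $e_w(Y')\le2^{-g}$, and a family $\mathcal F$ of subsets of $Y$, each of weight at most $18\sigma$, such that
\[
\{(W\setminus Y)\cup Y'\cup F:\ F\in\mathcal F\}
\]
is a clique split of $W$ of cost at most $24g$.
\end{lemma}

\begin{proof}
Let $B=\{v\in Y:w(N(v)\cap Y)>\sigma\}$. Then $w(B)\le e_w(Y)/\sigma\le\sigma$. In $H=G[Y\setminus B]$ every neighbourhood has weight at most $\sigma$. Let
\[
Y'=\{v\in V(H):w(N_H(v))\le2^{-g}\},\qquad Z=V(H)\setminus Y'.
\]
Then $e_w(Y')\le2^{-g}$. If $Z=\emptyset$, take $\mathcal F=\{B\}$.

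Otherwise draw $M=2^{2g}$ vertices of $H$ independently, with probabilities proportional to $w$, and let $D$ be the set drawn. Let $X$ be the set of vertices of $Z$ with a neighbour in $D$. A given vertex of $Z$ lies outside $X$ with probability at most
\[
(1-2^{-g})^M\le\exp(-2^g)\le2^{-g-1}\le\sigma/2.
\]
By Markov's inequality, $w(Z\setminus X)\le\sigma$ with probability at least $1/2$. Fix such a set $D$.

Apply Lemma~\ref{lem:container} to $H,D,X$ with $\Delta=\sigma$, and add $B\cup(Z\setminus X)$ to each container. The resulting family $\mathcal F$ has at most $(3M)^8\le2^{24g}$ members, each of weight at most $18\sigma$. Every clique in $Y\setminus Y'$ lies in one of them, as required.
\end{proof}

If $G$ is perfect, Lemma~\ref{lem:sparsify} also applies to its complement. So it holds with $\bar e_w$ in place of $e_w$ and a stable split in place of a clique split.

\section{Finding and merging sparse sets}

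The first lemma of this section is a weighted form, for perfect graphs, of a theorem of R\"odl \cite{Rodl}. We include a short proof by the method of Kleitman and Winston \cite{KW}.

\begin{lemma}\label{lem:rodl}
There is an absolute constant $\beta\in(0,1)$ with the following property. For every nonempty perfect graph $G$ and weight function $w$, there is a set $Y$ with
\[
w(Y)\ge\beta\,w(V(G))\qquad\text{and}\qquad \min\{e_w(Y),\bar e_w(Y)\}\le\bigl(w(Y)/72\bigr)^2 .
\]
\end{lemma}

\begin{proof}
Put $\eta=72^{-2}$. Choose an even integer $k\ge12$ with $1+4\eta^{-1}\ln k\le k/2$, and put $\beta=k^{-4}$. Scale $w$ so that $w(V(G))=1$, and order the vertices.

For $S\subseteq V(G)$, define the \emph{run on $S$} as follows. Start with $A=V(G)$, and repeat these steps.
\begin{itemize}
\item If $w(A)<\beta$, stop; the run \emph{fails}.
\item If no $v\in A$ has $w(N(v)\cap A)>\eta\,w(A)$, stop; the run \emph{succeeds}.
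\item Otherwise take the first such $v$. If $v\in S$, record $v$ and delete $N(v)$ from $A$. If $v\notin S$, delete $v$ from $A$.
\end{itemize}
Define runs in the complement of $G$ in the same way. If any run succeeds, we can take $Y=A$. So suppose that all runs fail.

Each recorded vertex multiplies $w(A)$ by at most $1-\eta$. Hence the set $T$ of recorded vertices has size at most $1+\eta^{-1}\ln(1/\beta)\le k/2$. The run on any set between $T$ and $S$ is identical to the run on $S$. If $S$ is stable, then $S\subseteq A$ throughout.

Draw $x_1,\dots,x_k$ independently from $w$. If $\{x_1,\dots,x_k\}$ is stable, there is a set $I$ of $k/2$ indices such that the other $k/2$ draws all lie in the final set of the run on $\{x_i:i\in I\}$. That final set has weight less than $\beta$. So the draws form a stable set with probability at most $2^k\beta^{k/2}=(2/k^2)^k$. The same bound holds for forming a clique.

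Now draw $k^2$ vertices. The probability that some $k$ of the draws form a clique or a stable set is at most
\[
2\binom{k^2}{k}(2/k^2)^k\le2(2e/k)^k<1.
\]
On the other hand, join two of the $k^2$ indices when their draws are adjacent. This gives a perfect graph on $k^2$ vertices, so $\alpha\omega\ge k^2$, and it always has a clique or a stable set of size $k$. This is a contradiction.
\end{proof}

The second lemma combines Lov\'asz's substitution theorem with the sampling argument used to test colourability \cite{GGR,AK}. It is important that multiplicities are halved exactly, up to rounding, with no further constant factor.

\begin{lemma}\label{lem:merge}
Let $G$ be perfect and $w(V(G))\le1$. Let $q\ge1$ be an integer and $0<\eps\le1/(4q)$. Let $Y_1,\dots,Y_{2q}$ satisfy $e_w(Y_i)\le\eps^{13}$, and let $m(v)=|\{i:v\in Y_i\}|$. Then there are sets $Z_1,\dots,Z_q$ with $e_w(Z_i)\le\eps$, and a set $B$ with $w(B)\le\eps$, such that every $v\notin B$ lies in $Z_i$ for at least $\lfloor m(v)/2\rfloor$ indices $i$.
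\end{lemma}

\begin{proof}
Put $d(v)=\lfloor m(v)/2\rfloor$. In this proof, a \emph{colouring} of $A\subseteq V(G)$ assigns to each $v\in A$ a set of $d(v)$ colours from $\{1,\dots,q\}$, so that adjacent vertices receive disjoint sets.

\medskip\noindent\emph{Claim 1. If every $A\cap Y_i$ is stable, then $A$ has a colouring.}

A clique $K\subseteq A$ meets each $Y_i$ at most once. So $\sum_{v\in K}m(v)\le2q$ and $\sum_{v\in K}d(v)\le q$. Substituting a clique of size $d(v)$ for each $v\in A$ gives a perfect graph with clique number at most $q$. This graph is $q$-colourable, which proves the claim.

\medskip
For a colouring $\varphi$ of $A$, let $V_i^\varphi$ be the set of vertices of $G$ with no neighbour in $A$ that has colour $i$. Put
\[
Z_i^\varphi=\{v\in V_i^\varphi:\ w(N(v)\cap V_i^\varphi)\le\eps\},\qquad
\Psi(\varphi)=\sum_{i=1}^q w(V_i^\varphi).
\]
Then $e_w(Z_i^\varphi)\le\eps$ and $0\le\Psi(\varphi)\le q$. Let $B^\varphi$ be the set of vertices $v$ that lie in $Z_i^\varphi$ for fewer than $d(v)$ indices $i$. Call $\varphi$ \emph{good} if $w(B^\varphi)\le\eps$. It suffices to find a good colouring of some set.

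\medskip\noindent\emph{Claim 2. If $v\in B^\varphi$ and $\varphi'$ is a colouring of $A\cup\{v\}$ extending $\varphi$, then $\Psi(\varphi')<\Psi(\varphi)-\eps$.}

We have $v\in V_i^\varphi$ for each of the $d(v)$ colours $i\in\varphi'(v)$. For at least one of them $v\notin Z_i^\varphi$. For that colour, $N(v)\cap V_i^\varphi$ has weight more than $\eps$ and is disjoint from $V_i^{\varphi'}$. No set $V_h^\varphi$ grows when $\varphi$ is extended, so the claim follows.

\medskip
Put $R=\lfloor q/\eps\rfloor+1$ and $s=\lceil2qR/\eps\rceil$. Take $R$ batches of $s$ independent draws. Each draw gives the vertex $v$ with probability $w(v)$, and gives nothing with the remaining probability. The total number of draws is
\[
Rs\le3qR^2/\eps\le12q^3/\eps^3\le\eps^{-6}.
\]
Two given draws are adjacent vertices of $Y_i$ with probability $e_w(Y_i)$. Hence the sample contains an edge inside some $Y_i$ with probability at most $2q\cdot\frac12\eps^{-12}\cdot\eps^{13}\le1/4$. By Claim~1, the set of all sampled vertices has a colouring $\psi$ with probability at least $3/4$.

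Define families $\Phi_0,\dots,\Phi_R$ of colourings as follows. The family $\Phi_0$ contains only the empty colouring. For each $\varphi\in\Phi_{r-1}$ that is not good, take the first vertex of batch $r$ that lies in $B^\varphi$, if there is one, and put all extensions of $\varphi$ to that vertex into $\Phi_r$. Then $|\Phi_r|\le2^{qr}$. By Claim~2, $\Phi_R=\emptyset$, because $R\eps>q$.

Batch $r$ is independent of $\Phi_{r-1}$. So the probability that some batch $r$ misses $B^\varphi$ for some $\varphi\in\Phi_{r-1}$ that is not good is at most
\[
\sum_{r=1}^R2^{q(r-1)}e^{-\eps s}\le(2/e^2)^{qR}\le1/4 .
\]
Thus, with probability at least $1/2$, there is no such miss and $\psi$ exists.

In that event, let $r$ be largest such that $\Phi_r$ contains a restriction $\varphi$ of $\psi$. Then $r<R$. If $\varphi$ were not good, batch $r+1$ would meet $B^\varphi$, and $\Phi_{r+1}$ would contain a restriction of $\psi$. So $\varphi$ is good.
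\end{proof}

\section{Building the splitting tree}

Fix a perfect graph $G$ and an integer $q\ge9$. With $\beta$ as in Lemma~\ref{lem:rodl}, put
\[
\delta=\beta/4,\qquad \delta_j=\delta-2j/q,\qquad t_j=q\,2^j .
\]

A \emph{$\rho$-system} in a set $W$, with respect to $w$, is a list $Y_1,\dots,Y_{2q}$ of subsets of $W$ such that
\[
e_w(Y_i)\le\rho\quad(i\le q),\qquad \bar e_w(Y_i)\le\rho\quad(i>q).
\]
We call the first $q$ sets \emph{sparse} and the others \emph{dense}. The sets may overlap, repeat or be empty. The \emph{multiplicity} of $v$ is $m(v)=|\{i:v\in Y_i\}|$, so $m(v)\le2q$. Intersecting a $\rho$-system with a subset of $W$ gives a $\rho$-system in that subset, with the same multiplicities there.

The next proposition measures two kinds of progress at once. A vertex contributes little to the sum below if it has been discarded, or if it lies in many very sparse or very dense sets.

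\begin{proposition}\label{prop:rec}
Let $j\ge0$ be an integer with $\delta_j\ge0$. Let $W\subseteq V(G)$, and let $w$ be a weight function on $W$ with $w(W)\le1$. Then there is a splitting tree with root $W$ and cost at most $4000(j+1)\,q\,t_j$ such that every leaf $W'$ has a $2^{-82t_j}$-system, with respect to $w$, whose multiplicities satisfy
\[
\sum_{v\in W'}w(v)\,2^{-2^jm(v)}\le2^{-\delta_jt_j}.
\]
\end{proposition}

\begin{proof}
We use induction on $j$ and describe the tree along an arbitrary branch. An empty set satisfies the conclusion, so we stop whenever the current set is empty.

\medskip\noindent\textbf{The case $j=0$.}
Here $t_0=q$. We perform $q$ rounds, maintaining a current set $U$ and a weight function $u$ on it. Initially $U=W$ and $u=w$.

In each round, apply Lemma~\ref{lem:rodl} to $G[U]$ and $u$ to obtain $Y$. Suppose that $e_u(Y)\le(u(Y)/72)^2$; in the other case do the same in the complement. Apply Lemma~\ref{lem:sparsify} to $Y\subseteq U$ with weights $u/u(Y)$, with $\sigma=1/72$ and with $g=84q$. Perform the resulting split. The next set has the form
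\[
(U\setminus Y)\cup Y'\cup F,\qquad\text{where } u(F)\le u(Y)/4 .
\]
Record $Y'$ as a sparse set (as a dense set in the complementary case), and halve $u$ on $Y'$. The new total weight is at most
\[
u(U)-u(Y)+\tfrac12u(Y)+\tfrac14u(Y)\le(1-\beta/4)\,u(U)\le2^{-\delta}u(U).
\]

Throughout we have $u(U)\le1$ and $w\le2^qu$. When a sparse set $Y'$ is produced, $e_u(Y')\le2^{-84q}$, and so $e_w(Y')\le2^{-82q}$. The same holds for dense sets with $\bar e_w$.

Intersect the recorded sets with the final set $W'$ and pad the list with empty sets. This gives a $2^{-82q}$-system. The final weight of $v\in W'$ is $w(v)2^{-m(v)}$, and the final total weight is at most $2^{-\delta q}$, as required. The cost is at most $q\cdot24\cdot84q\le4000\,q\,t_0$.

\medskip\noindent\textbf{From $j$ to $j+1$.}
Write $t=t_j$, so that $t_{j+1}=2t$.

\smallskip\noindent\emph{Step 1: apply the induction hypothesis twice.}
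Apply it to $W$ and $w$. We reach a leaf $W_1$ with a system whose multiplicities we call $m_1$. Put
\[
z=\sum_{v\in W_1}w(v)2^{-2^jm_1(v)},\qquad w_1(v)=\frac{w(v)2^{-2^jm_1(v)}}{z}\quad(v\in W_1).
\]
Then $z\le2^{-\delta_jt}\le1$ and $w_1(W_1)=1$. Since $2^jm_1(v)\le2t$, we have $w\le2^{2t}w_1$ on $W_1$.

Apply the induction hypothesis to $W_1$ and $w_1$. We reach a leaf $W_2$ with a $2^{-82t}$-system with respect to $w_1$, whose multiplicities we call $m_2$. Then
\begin{equation}\label{eq:two}
\sum_{v\in W_2}w(v)\,2^{-2^j(m_1(v)+m_2(v))}\le z\,2^{-\delta_jt}\le2^{-2\delta_jt}. \tag{$*$}
\end{equation}
Restrict the first system to $W_2$. Because $w\le2^{2t}w_1$, both systems are $2^{-78t}$-systems with respect to $w$. Together they have $2q$ sparse sets and $2q$ dense sets.

\smallskip\noindent\emph{Step 2: merge.}
Put $\eps=2^{-6t}$. Then $\eps^{13}=2^{-78t}$, and $\eps\le1/(4q)$ since $t\ge q$. Apply Lemma~\ref{lem:merge} to the $2q$ sparse sets in $G[W_2]$, and to the $2q$ dense sets in its complement.

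We obtain an $\eps$-system $Z_1,\dots,Z_{2q}$ in $W_2$ and a set $B$ with $w(B)\le2\eps$. Each of the two roundings loses at most $1/2$, so
\[
|\{i:v\in Z_i\}|\ge\tfrac12\bigl(m_1(v)+m_2(v)\bigr)-1\qquad\text{for all }v\in W_2\setminus B.
\]
This step involves no split.

\smallskip\noindent\emph{Step 3: make the sets sparser and denser.}
Apply Lemma~\ref{lem:sparsify} to each $Z_i\subseteq W_2$, with $\sigma=2^{-3t}$ and $g=164t$, working in the complement when $i>q$. This gives sets $Z_i'\subseteq Z_i$ and $2q$ splits of $W_2$. Perform these splits one after another, restricting each to the current set. A resulting leaf has the form
\[
W'=\bigcap_{i=1}^{2q}\bigl((W_2\setminus Z_i)\cup Z_i'\cup F_i\bigr),\qquad\text{where } w(F_i)\le18\cdot2^{-3t}.
\]
Since $g=82t_{j+1}$, the sets $Z_i'\cap W'$ form a $2^{-82t_{j+1}}$-system in $W'$. Let $m$ denote its multiplicities.

\smallskip\noindent\emph{The inequality.}
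Let $E=B\cup F_1\cup\dots\cup F_{2q}$. As $t\ge q\ge9$, we have $38q\le2^t$, and so
\[
w(E)\le38q\,2^{-3t}\le2^{-2t}.
\]
If $v\in W'\setminus E$ and $v\in Z_i$, then $v\in Z_i'$. Hence every $v\in W'\setminus E$ satisfies
\[
2^{j+1}m(v)\ge2^j\bigl(m_1(v)+m_2(v)\bigr)-2^{j+1}.
\]
Using \eqref{eq:two}, $\delta_j\le1$ and $2^{j+1}=t_{j+1}/q$, we conclude that
\begin{align*}
\sum_{v\in W'}w(v)\,2^{-2^{j+1}m(v)}
&\le2^{2^{j+1}-2\delta_jt}+2^{-2t}\le2^{1+2^{j+1}-\delta_jt_{j+1}}\\
&\le2^{-(\delta_j-2/q)t_{j+1}}=2^{-\delta_{j+1}t_{j+1}}.
\end{align*}

\smallskip\noindent\emph{The cost.}
Step 1 costs at most $2\cdot4000(j+1)qt=4000(j+1)\,q\,t_{j+1}$. Step 3 costs at most $2q\cdot24\cdot164t=3936\,q\,t_{j+1}$. The total is at most $4000(j+2)\,q\,t_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Put $\ell=\lceil\log\log n\rceil\ge1$ and $q=\lceil4\ell/\delta\rceil\ge16$. Let $j\ge0$ be least with $t_j\ge(4/\delta)\log n$. Since $q\ge4/\delta$, we have $j\le\ell$, and hence $\delta_j\ge\delta/2$. Also $t_j\le\max\{q,(8/\delta)\log n\}=O(\log n)$.

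Apply Proposition~\ref{prop:rec} to $V(G)$, giving every vertex weight $1/n$. The tree has cost
\[
O\bigl((j+1)\,q\,t_j\bigr)=O\bigl(\log n\,(\log\log n)^2\bigr).
\]

Consider a leaf $W'$ and its system $Y_1,\dots,Y_{2q}$. The sum in the proposition is at most $2^{-\delta_jt_j}\le n^{-2}$. A vertex of multiplicity zero would contribute $1/n$ to it, so the sets $Y_i$ cover $W'$. Moreover $2^{-82t_j}<n^{-2}$, so each sparse set is stable and each dense set is a clique.

We extend the tree below $W'$ by treating $Y_1,\dots,Y_{2q}$ in turn. Let $U$ be the current set. If $U\cap Y_i\neq\emptyset$, use the family
\[
\{(U\setminus Y_i)\cup\{y\}:\ y\in U\cap Y_i\}.
\]
It is a clique split if $Y_i$ is stable, and a stable split if $Y_i$ is a clique. These splits cost at most $2q\lceil\log n\rceil$ in total, and leave at most $2q$ vertices.

Finally, split the remaining set into all its cliques, at cost at most $2q$. Split each nonempty clique into its singletons; this is a stable split of cost at most $\lceil\log2q\rceil$. Every leaf now has at most one vertex, and the additional cost is $O(\log n\log\log n)$.
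\end{proof}

\section{Running time}

It remains to prove the last sentence of Theorem~\ref{thm:main}. The objects in Section~\ref{sec:deduce} can be written down in time polynomial in $n$ and the size of the tree. So it suffices to construct the tree.

Let $h_j$ be the maximum number of splits on a branch in Proposition~\ref{prop:rec}. Then $h_0\le q$ and $h_{j+1}\le2h_j+2q$, so $h_j\le3t_j$. The final tree therefore has depth $O(\log n)$ and $n^{O((\log\log n)^2)}$ nodes.

Every value $t_j$ that occurs is $O(\log n)$. Hence all the parameters $2^g$ and $1/\eps$ are polynomial in $n$. Every weight function used is rational with $O(\log n)$ bits per vertex. Indeed, it is obtained from the uniform weights by normalizations and by at most $q+2\sum_jt_j=O(\log n)$ halvings of each weight. Each application of a lemma then takes expected polynomial time, as follows.
\begin{itemize}
\item The containers of Lemma~\ref{lem:container} are given explicitly by breadth-first search and shortest path computations.
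\item In Lemma~\ref{lem:sparsify}, a random set $D$ works with probability at least $1/2$. We check it and repeat if necessary.
\item In Lemma~\ref{lem:rodl}, some run succeeds. It is identical to the run on its set of recorded vertices, which has size at most the constant $k/2$. We try all sets of at most this size, in the graph and in its complement.
\item In Lemma~\ref{lem:merge}, we draw the sample and check that it meets each $Y_i$ in a stable set. We then compute $\psi$ by optimally colouring a perfect graph on at most $qn$ vertices, which takes polynomial time by \cite{GLS} or \cite{AKT}. We do not list the families $\Phi_r$, but follow only the restriction of $\psi$ from batch to batch. With probability at least $1/2$ this reaches a good colouring. Otherwise we repeat.
\end{itemize}
Every random choice is checked before it is used, so the output is always correct. This completes the proof of Theorem~\ref{thm:main}.

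\begin{thebibliography}{99}\small

\bibitem{AKT} A.~A. Ahmadi, P.~K. Kothari, Y. Tang. A polynomial-time algorithm for coloring perfect graphs based on walk counting. arXiv:2607.09309, 2026.

\bibitem{AK} N. Alon, M. Krivelevich. Testing $k$-colorability. \emph{SIAM J. Discrete Math.} 15 (2002), 211--227.

\bibitem{AF} M. Aprile, Y. Faenza. Extended formulations from communication protocols in output-efficient time. arXiv:1811.08529.

\bibitem{AFFHM} M. Aprile, Y. Faenza, S. Fiorini, T. Huynh, M. Macchia. Extension complexity of stable set polytopes of bipartite graphs. arXiv:1702.08741.

\bibitem{BBGJK} K. Balodis, S. Ben-David, M. G\"o\"os, S. Jain, R. Kothari. Unambiguous DNFs and Alon--Saks--Seymour. \emph{Proc. FOCS 2021}.

\bibitem{BLT} N. Bousquet, A. Lagoutte, S. Thomass\'e. Clique versus independent set. \emph{European J. Combin.} 40 (2014), 73--92.

\bibitem{CLSS} M. Chudnovsky, A. Lagoutte, P. Seymour, S. Spirkl. Colouring perfect graphs with bounded clique number. \emph{J. Combin. Theory Ser. B} 122 (2017), 757--775.

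\bibitem{CLMTV} M. Chudnovsky, I. Lo, F. Maffray, N. Trotignon, K. Vu\v{s}kovi\'c. Coloring square-free Berge graphs. \emph{J. Combin. Theory Ser. B} 135 (2019), 96--128.

\bibitem{Chv} V. Chv\'atal. On certain polytopes associated with graphs. \emph{J. Combin. Theory Ser. B} 18 (1975), 138--154.

\bibitem{Farber} M. Farber. On diameters and radii of bridged graphs. \emph{Discrete Math.} 73 (1989), 249--260.

\bibitem{Fox} J. Fox. A bipartite analogue of Dilworth's theorem. \emph{Order} 23 (2006), 197--209.

\bibitem{GGR} O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. \emph{J. ACM} 45 (1998), 653--750.

\bibitem{Goos} M. G\"o\"os. Lower bounds for clique vs.\ independent set. \emph{Proc. FOCS 2015}.

\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

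\bibitem{HL} H. Hu, M. Laurent. On the linear extension complexity of stable set polytopes for perfect graphs. \emph{European J. Combin.} 80 (2019), 247--260.

\bibitem{KW} D.~J. Kleitman, K.~J. Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.} 41 (1982), 167--172.

\bibitem{LT} A. Lagoutte, T. Trunck. Clique--stable set separation in perfect graphs with no balanced skew-partitions. arXiv:1312.2730.

\bibitem{Lov} L. Lov\'asz. Normal hypergraphs and the perfect graph conjecture. \emph{Discrete Math.} 2 (1972), 253--267.

\bibitem{Pab} C. Pabbaraju. Optimal unambiguous DNFs and Alon--Saks--Seymour. arXiv:2608.02533, 2026.

\bibitem{Rodl} V. R\"odl. On universality of graphs with uniformly distributed edges. \emph{Discrete Math.} 59 (1986), 125--134.

\bibitem{SS} A. Scott, P. Seymour. Induced subgraphs of graphs with large chromatic number. I. Odd holes. \emph{J. Combin. Theory Ser. B} 121 (2016), 68--84.

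\bibitem{Y} M. Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43 (1991), 441--466. Preliminary version in \emph{Proc. STOC 1988}.

\end{thebibliography}
\end{document}
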